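\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title{Conformal operators on densities and weighted forms; their positivity on arbitrary closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Positivity of the conformal Laplacian restricts the topology of a closed manifold. We show that, among the GJMS operators and their Branson--Gover generalisations to weighted forms, this behaviour is exceptional. For each $\ell\geq2$, every closed manifold of sufficiently large dimension has a metric whose GJMS operator of order $2\ell$ is positive. In every dimension $n\geq5$, every closed manifold has a metric for which all the operators $L^\ell_k$ with $k\geq1$ and $k+\ell<n/2$ are positive at once.
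\end{abstract}

\maketitle

\section{Introduction}

On a closed Riemannian manifold the conformal Laplacian is positive exactly when the conformal class contains a metric of positive scalar curvature. Its sign therefore carries topological information. It is never positive on a torus \cite{GL,SY}, and on a spin manifold the $\hat A$-genus forces it to have many small eigenvalues \cite{BD}.

The conformal Laplacian is the first of the GJMS operators $P_{2\ell}=\Delta^\ell+\cdots$ of \cite{GJMS}. These are in turn the case $k=0$ of the conformally invariant operators of Branson and Gover \cite{BG},
$$L^\ell_k:\mathcal E^k[w]\to\mathcal E^k[w-2\ell],\qquad w=k+\ell-n/2,$$
which act on $k$-forms of conformal weight $w$. See \cite{CG} for a survey. When $w<0$ the operator $L^\ell_k$ is formally self-adjoint and has positive leading symbol. We call it {\em positive} if all its eigenvalues are positive. This is a property of the conformal class.

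Positivity of $P_{2\ell}$ is a standing hypothesis in the existence and compactness theory for metrics of constant Q-curvature \cite{MV,MP}. For the Paneitz operator $P_4$ it is well understood when the scalar curvature is positive \cite{XY,GM,Li}, and it is preserved by connected sums \cite{XY}. At higher orders, and on forms, it has mainly been verified through explicit formulae. In particular the factorisations of Gover \cite{Go}, Fefferman--Graham \cite{FG} and Gover--\v Silhan \cite{GS} show that all the operators with $w<0$ are positive on an Einstein manifold of positive scalar curvature. In the other direction, metrics with many negative eigenvalues are constructed in \cite{CGJP}. These results do not say which manifolds carry a positive operator, even in the case of the torus.

Our purpose is to show that the topological obstructions belong to the conformal Laplacian alone.

\begin{theorem}\label{mainP}
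For each $\ell\geq2$ there is an $n_0(\ell)$ such that every closed manifold of dimension $n\geq n_0(\ell)$ has a Riemannian metric for which $P_{2\ell}$ is positive.
\end{theorem}

\begin{theorem}\label{mainL}
Every closed manifold of dimension $n\geq5$ has a Riemannian metric for which all the operators $L^\ell_k$ with $k,\ell\geq1$ and $k+\ell<n/2$ are positive. It may be chosen to agree with a given metric outside finitely many disjoint balls of arbitrarily small diameter and total volume.
\end{theorem}

\noindent Thus, for fixed $(k,\ell)$ and large $n$, positivity of $L^\ell_k$ is topologically obstructed if and only if $(k,\ell)=(0,1)$. We do not estimate $n_0(\ell)$, and our argument does not decide whether Theorem \ref{mainP} holds for all $n>2\ell$.

A thin handle joining two points couples the values of a form at these points through an orthogonal matrix, which we are free to choose. For $k\geq1$ suitable choices produce a positive potential (Section \ref{handles}). The handles are then removed by surgery along circles (Section \ref{circles}). The usual surgery necks are of no use for this, as the operators are not known explicitly on them. We build the neck from conformally flat pieces and Schwarzschild--de Sitter metrics, so that the factorisation of \cite{GS} applies.

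For $k=0$ there is no matrix to choose, but handles still reduce the problem to an inequality for vector valued functions whose values make acute angles (Section \ref{high}). In Section \ref{cells} we prove this inequality by collapsing circles near submanifolds of codimension less than $2\ell$. The source of positivity depends on the parity of $\ell$. For even $\ell$ it is that $P_{2\ell}$ is nearly a square in high dimensions. For odd $\ell$ it is the instability of the Schwarzschild metric.

The production of a potential by many small modifications is an idea of Cioranescu--Murat \cite{CM} and, for curvature, of Lohkamp \cite{Lo}. The conformal description of surgery that we use follows Ammann--Dahl--Humbert \cite{ADH}.

\section{Background: conformal operators and their energy}

\subsection{The operators}
Throughout $k\geq0$, $\ell\geq1$, $k+\ell<n/2$, and we put $s=n-2\ell$ and $L=L^\ell_k$. We write $D=d+\delta$ and $\Delta=D^2\geq0$. By \cite[Theorem 2.1]{BG}, $L$ is natural, formally self-adjoint and conformally invariant. So the {\em energy}
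$$E(u)=\int\langle u,Lu\rangle\,dv$$
is unchanged when $(g,u)$ is replaced by $(\Omega^2g,\Omega^wu)$. We write $E(u,v)$ for its polarisation. Integrating by parts, we regard $E(u)$ as the integral of a natural quadratic expression in $u,\ldots,\na^\ell u$. For $k=0$ we take this to be $|\na^\ell u|^2$ plus terms with a curvature factor.

Where $\Ric=(n-1)\Lambda g$ we have, with a suitable normalisation of $L$,
\begin{equation}\label{fact}
L=\prod_{i=1}^\ell(a_i\,d\delta+\delta d+b_i\Lambda).
\end{equation}
Here $b_i=(i-1-w)(w-i+n-2k)$ and $a_i=b_i/((i-w)(w-i+n-2k+1))$ are positive. This is \cite[Theorem 1.1]{GS} for $k\geq1$; for $k=0$ see \cite{Go,FG}. In particular $L$ is positive on the round sphere, and on a Ricci flat manifold $E(u)$ is comparable to $\|D^\ell u\|^2$. Norms without a subscript are $L^2$ norms.

\subsection{Coercivity and localisation}
By {\em bounded curvature} we mean bounds on the curvature and on a sufficiently large fixed number of its derivatives. Closeness of metrics is understood in the corresponding $C^N$ norm. No bound on the injectivity radius is assumed. Commuting derivatives and interpolating gives, for compactly supported $u$, the G\aa rding inequality
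\begin{equation}\label{garding}
E(u)\geq c\|\na^\ell u\|^2-C\|u\|^2.
\end{equation}
The constants depend only on $n,k,\ell$ and the curvature bounds, and $C$ tends to zero with these bounds. A metric is {\em coercive} if $E(u)\geq c\|u\|^2_{H^\ell}$, with $c>0$, for all compactly supported $u$. On a closed manifold this is equivalent to positivity of $L$.

\begin{lemma}\label{glue}
Let $g$ have bounded curvature, and let $\sum\chi_a^2=1$, where the $\chi_a\geq0$ have supports of bounded multiplicity and $|\na^j\chi_a|\leq\eta$ for $1\leq j\leq\ell$. Suppose that near each support $g$ is $\eta$-close to a metric that is coercive with constant $c$. If $\eta$ is small in terms of $c$ and these bounds, then $g$ is coercive with constant $c/2$.
\end{lemma}

\begin{proof}
By the Leibniz rule, $E(u)-\sum E(\chi_au)$ and $\|u\|_{H^\ell}^2-\sum\|\chi_au\|_{H^\ell}^2$ are $O(\eta)\|u\|^2_{H^\ell}$. The changes of metric produce errors of the same size.
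\end{proof}

We mostly apply this to a metric $r^{-2}g$ of bounded curvature, where $|\na^jr|\leq Cr^{1-j}$. In terms of $g$, its $H^\ell$ norm is equivalent to
$$\|u\|_r^2=\sum_{j=0}^\ell\|r^{j-\ell}\na^ju\|^2.$$
Iterating Hardy's inequality gives
\begin{equation}\label{hardy}
\|u\|_r\leq C\|u\|_{H^\ell}
\end{equation}
when $r$ is comparable to the distance to a closed submanifold of codimension greater than $2\ell$. The same holds if $r$ is the distance to the boundary of a smooth domain in which $u$ is supported.

\section{The energy of a handle}\label{handles}

Let $B,B'\subset M$ be disjoint unit balls near which the metric is Euclidean, with centres $0,0'$. Given $A\in O(n)$ and $\ep<1/4$, remove the concentric balls of radius $\ep$ and glue by the M\"obius map $\gamma(x)=\ep^2Ax/|x|^2$. The result is a conformal manifold $M'$. We also write $A$ for the induced map of $\Lambda^k\R^n$. For a form $u$ on $M'$, let $\tilde u\in H^\ell(M)$ be the form which equals $u$ outside $B\cup B'$ and solves $L\tilde u=0$ inside.

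\begin{lemma}\label{handle}
There are constants $\kappa,C>0$, depending only on $n,k,\ell$, with
$$E_{M'}(u)\geq E_M(\tilde u)-2\kappa\ep^s\langle A\tilde u(0),\tilde u(0')\rangle-C\ep^{s+2}\|\tilde u\|^2_{L^2(B\cup B')}.$$
For several disjoint handles the correction terms add. If $\tilde u=0$ and $u\neq0$ then $E_{M'}(u)>0$.
\end{lemma}

\begin{proof}
Let $R_x$ be the reflection in $x^\perp$ and put $K(x)=|x|^{-s}\Lambda^kR_x$. The columns of $K$ are inversions of constant forms, so $LK=0$ off the origin. By homogeneity and $O(n)$-equivariance, $LK=\kappa\delta_0\,\mathrm{id}$ for some $\kappa$. Since $k<n/2$, the trace of $K$ is a positive multiple of $|x|^{-s}$, whose Fourier transform is positive. The symbol of $L$ is positive too, so $\kappa>0$.

The contribution of a handle to $E_{M'}(u)-E_M(\tilde u)$ depends only on the restriction of $u$ to that handle. We may thus assume that $B$ and $B'$ lie in two copies of $\R^n\cup\{\infty\}$ and that $u$ vanishes near both points at infinity. Then $M'$ is the conformal sphere. This already gives the last assertion. Let $h,h'$ be the two components of $\tilde u$, and put $v=\gamma^*h'$. Since $u-h\in H^\ell_0(B)$ we have $E(u,h)=E(h)$, and likewise $E(u,v)=E(h')$. Expanding $E(u-h-v)\geq0$ gives
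$$E(u)\geq E(h)+E(h')-2E(h,v).$$
Let $\chi\in C_c^\infty(B)$ equal $1$ for $|x|\leq1/2$. Then $E(h,v)=\int\langle h,L((1-\chi)v)\rangle$, and the integrand is supported in $1/2\leq|x|<1$. There interior estimates for $h'$ give, with all derivatives,
$$v(x)=\ep^sK(x)A^{-1}h'(\gamma x)=\ep^sK(x)A^{-1}h'(0')+O(\ep^{s+2})\|h'\|_{L^2(B')}.$$
Finally $\int\langle h,L((1-\chi)K\xi)\rangle=\kappa\langle h(0),\xi\rangle$ for constant $\xi$, because $Lh=0$ in $B$.
\end{proof}

\begin{proposition}\label{stable}
Let $(M,g)$ be closed. All the operators $L^\ell_k$ with $k\geq1$ can be made positive by a modification inside finitely many disjoint balls of arbitrarily small diameter and total volume. Each ball is replaced by its connected sum with copies of $S^1\times S^{n-1}$.
\end{proposition}

\begin{proof}
Let $A$ run over the diagonal matrices with entries $\pm1$ and determinant $-1$. For these $\gamma$ preserves orientation. Put $A_J=\prod_{j\in J}A_{jj}$ and $m(A)=\sum_{1\leq|J|<n/2}(1-A_J)$, a non-negative integer. Since $\sum_AA_J=0$ unless $|J|$ is $0$ or $n$,
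\begin{equation}\label{average}
\sum_Am(A)\Lambda^kA=-2^{n-1}\mathrm{id}\qquad(1\leq k<n/2).
\end{equation}
In a Euclidean ball of fixed radius $\rho_0$ place $m(A)$ handles of each type $A$, all with the same $\ep$. Fix $\rho\gg\rho_0$. Scale $g$ by a large constant, choose a maximal $\rho$-separated set, flatten the metric on the $\rho_0$-balls about its points, and put a copy of this cluster of handles in each. The curvature bounds of the flattened metric tend to zero as the scale increases.

Let $\bar u$ be the mean of $\tilde u$ over one such ball $B_{\rho_0}$. By interior estimates and the Poincar\'e inequality, the values of $\tilde u$ at the centres of the unit balls differ from $\bar u$ by at most $C\|\na\tilde u\|_{L^2(B_{\rho_0})}$. By \eqref{average}, the leading terms in Lemma \ref{handle} for this cluster therefore sum to at least $\ep^s(c|\bar u|^2-C\|\na\tilde u\|^2_{L^2(B_{\rho_0})})$. The $\rho$-balls cover $M$ with bounded multiplicity. Applying the Poincar\'e inequality to $|\tilde u|$ on them we get, for small $\ep$,
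$$E_{M'}(u)\geq E_M(\tilde u)+\ep^s\bigl(c\|\tilde u\|^2-C\|\na\tilde u\|^2\bigr),$$
with constants independent of the scale. Now $C\|\na\tilde u\|^2\leq\frac c2\|\tilde u\|^2+C'\|\na^\ell\tilde u\|^2$. Take first $\ep$ small and then the scale large. By \eqref{garding} we obtain $E_{M'}(u)\geq\frac c4\ep^s\|\tilde u\|^2$ for each of the finitely many pairs $(k,\ell)$. Positivity follows from the last part of Lemma \ref{handle}. The proportion of the volume that has been modified is $O((\rho_0/\rho)^n)$.
\end{proof}

\section{Surgery along circles}\label{circles}

In this section $n\geq2\ell+3$, which is automatic if $k\geq1$. We write $S$ for the unit sphere $S^{n-2}$.

\subsection{Hyperbolic surfaces}

\begin{lemma}\label{surface}
The products $\Sigma\times S$, where $\Sigma$ is a complete oriented hyperbolic surface, are coercive with a constant independent of $\Sigma$.
\end{lemma}

\begin{proof}
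The space $H^2\times S$ is $\R^n\setminus\R$ with the metric $r^{-2}|dx|^2$, where $r$ is the distance to the line. So $E\geq0$ on it. Moreover $\kappa^{-1}K$ gives a Green kernel of norm $\kappa^{-1}(2\cosh t-2\cos\phi)^{-s/2}$, where $t,\phi$ are the distances in the two factors. As $2<s<n$ this has a finite integral $C_0$. By cutting off we see that $\sup|u|\leq C_0\sup|Lu|$ for every form $u$ that is bounded with all derivatives.

Write $\Sigma=\Gamma\backslash H^2$ and decompose $L^2(\Gamma\backslash PSL_2(\R))$ into irreducible unitary representations $\pi$. Decompose the forms on $S$ into $SO(n-1)$-isotypic components $V$. Then $L$ becomes a direct integral of Hermitian matrices $L(\pi,V)$, acting on the degree $k$ parts of the finite dimensional spaces $(\pi\otimes\Lambda^*\R^2\otimes V)^{SO(2)}$. An eigenvector gives, through matrix coefficients, an eigenform on $H^2\times S$ that is bounded with all derivatives. So no $L(\pi,V)$ has an eigenvalue in $(-1/C_0,1/C_0)$.

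For the principal and discrete series $L(\pi,V)\geq0$, by the Plancherel theorem on $H^2$. The principal and complementary series form one family, indexed by the Laplace eigenvalue $\lambda>0$. If $\psi$ is the spherical vector, then in the basis $\psi$, $d\psi/\sqrt\lambda$, $*d\psi/\sqrt\lambda$, $*\psi$ the matrix $L(\pi,V)$ is polynomial in $\sqrt\lambda$. The trivial representation gives a diagonal block at $\lambda=0$. Eigenvalues cannot cross the gap, so $L(\pi,V)\geq1/C_0$ for all $\pi$. Now use \eqref{garding}.
\end{proof}

\subsection{Schwarzschild caps}
The Riemannian Schwarzschild metric on $\R^2\times S$ is
$$g_\infty=Vd\theta^2+V^{-1}dr^2+r^2g_S,\qquad V=1-r^{3-n},\quad r\geq1,$$
where $\theta$ has period $4\pi/(n-3)$. It is Ricci flat and asymptotic to $S^1\times\R^{n-1}$. Let $\mathcal H$ be the completion of the compactly supported $k$-forms in $\|\cdot\|_r$, and put $\omega=r^{2-n}dr\wedge d\theta$.

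\begin{lemma}\label{kernel}
If $k\neq2$ then $E(u)\geq c\|u\|_r^2$ on $\mathcal H$. If $k=2$ this holds on a closed complement of $\R\omega$.
\end{lemma}

\begin{proof}
Commuting derivatives, and using Hardy's inequality on the end (where $n-1>2\ell$), we get $\|u\|_r\leq C(\|D^\ell u\|+\|u\|_{H^{\ell-1}(\Omega)})$ for a compact $\Omega$. By Rellich's theorem the space $\mathcal N=\{u\in\mathcal H:D^\ell u=0\}$ is finite dimensional, and the inequality holds on any closed complement. It remains to find $\mathcal N$.

Let $u\in\mathcal N$, suppose that $D^ju=0$ with $1\leq j\leq\ell$, and put $v=D^{j-1}u$. Since $r^{-\ell}v\in L^2$, the mean value inequality on the universal cover of the end shows that $v\to0$. By the Weitzenb\"ock formula $\Delta|v|\leq Cr^{1-n}|v|$. For large $r$ both $r^{3-n}-r^{2-n}$ and $1+r^{-1/2}$ are supersolutions, so the maximum principle gives $v=O(r^{3-n})$. If $j\geq2$, write $v=Dv'$ with $v'=D^{j-2}u$ and integrate $|v|^2$ by parts against a cut-off. The error is bounded by the product of the $L^2$ norms of $r^{\ell-1}v$ and $r^{-\ell}v'$ on $R<r<2R$. The first is bounded because $n\geq2\ell+3$, and the second tends to zero. Hence $v=0$. By induction $Du=0$ and $u=O(r^{3-n})$.

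If $k\leq1$ then $|u|$ is subharmonic, so $u=0$. If $k\geq2$ then $n\geq7$, and we use an argument of Hitchin \cite{Hi}. For a generator $X$ of $SO(2)\times SO(n-1)$, the form $\mathcal L_Xu=d\iota_Xu$ lies in $\mathcal N$, so it is coclosed and $O(r^{3-n})$. Integration by parts, with error $O(R^{5-n})$, shows that it vanishes. An invariant form of degree $2\leq k<n-2$ is $f(r)dr\wedge d\theta$, and $\delta u=0$ forces $u\in\R\omega$.
\end{proof}

A small positive Einstein constant removes the null vector $\omega$.

\begin{lemma}\label{cap}
There is a metric $g_R$ on $\R^2\times S$, equal to a flat product $S^1\times\R^{n-1}$ outside a compact set, such that $r^{-2}g_R$ is coercive for all the pairs $(k,\ell)$ of this section.
\end{lemma}

\begin{proof}
Let $\chi$ be a cut-off equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For large $R$ put $\Lambda=R^{-3}$ and
\begin{gather*}
V_R=1-\chi(r/R)\bigl((1-\Lambda)r^{3-n}+\Lambda r^2\bigr),\\
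g_R=c_R^2V_Rd\theta^2+V_R^{-1}dr^2+r^2g_S.
\end{gather*}
Here $c_R=(n-3)/V_R'(1)$, which makes $g_R$ smooth at $r=1$. The metrics $r^{-2}g_R$ converge uniformly, with all derivatives, to $r^{-2}g_\infty$. So the inequalities of Lemma \ref{kernel} hold for the energy $E_R$ of $g_R$, uniformly for large $R$. Only $k=2$ remains, and then $n\geq2\ell+5$.

The form $\omega$ is closed and coclosed for every $g_R$. For $r<R$ we have $\Ric=(n-1)\Lambda g_R$, so \eqref{fact} gives $L\omega=b_1\cdots b_\ell\Lambda^\ell\omega$. For $r\geq R$ we have $L\omega=O(r^{2-n-2\ell})$. Hence
\begin{align*}
E_R(\omega)&\geq c\Lambda^\ell-CR^{3-n-2\ell},\\
E_R(\omega,v)^2&\leq C\|r^\ell L\omega\|^2\|v\|_r^2\leq C(\Lambda^{2\ell}+R^{3-n-2\ell})\|v\|_r^2.
\end{align*}
As $\ell<n-3$, we have $R^{3-n-2\ell}=o(\Lambda^\ell)$. So $E_R$ is coercive on $\mathcal H$ for large $R$.
\end{proof}

\subsection{The surgery}
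Let $Z\subset M$ be an embedded $j$-sphere with a framed normal bundle and with $n-j>2\ell$. Let $r$ be a positive function on $M\setminus Z$ which near $Z$ is the distance to $Z$. If $L$ is positive on $M$, then $r^{-2}g$ is coercive on $M\setminus Z$ by \eqref{hardy}. In Fermi coordinates, with $t=-\log r$, this metric is $O(e^{-t})$-close to
\begin{equation}\label{end}
dt^2+e^{2t}g_Z+g_{S^{n-j-1}}.
\end{equation}

\begin{theorem}\label{surgery}
Let $n\geq2\ell+3$. If $L^\ell_k$ is positive on a closed manifold $(M,g)$, then it is positive for some metric on any manifold obtained from $M$ by surgery along a circle. One metric serves for all such pairs $(k,\ell)$, and it agrees with $g$ outside any given neighbourhood of the circle.
\end{theorem}

\begin{proof}
Scale so that the circle has length $1$. The surface factor in \eqref{end} is then the hyperbolic cusp $dt^2+e^{2t}d\theta^2$, with $\theta\in\R/\mathbb Z$. Let $T$ be large and let $N>e^{2T}$ be an integer. Give $\Sigma=\mathbb C^*\setminus\{z^N=1\}$ its complete hyperbolic metric. It is an $N$-fold cyclic cover of the thrice punctured sphere. So its cusp at $\infty$ contains a copy of $\{t\leq\log N\}$, the other cusps contain copies of $\{t\leq0\}$, and these are disjoint. Remove $\{t<T\}$ from the cusp at $\infty$, remove $\{t>2T\}$ from $M\setminus Z$, and glue $\Sigma\times S$ to $M\setminus Z$ along $T\leq t\leq2T$.

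The end of the cap $r^{-2}g_R$ is also a cusp times $S$, with coordinate $t'\to-\infty$. Join each remaining cusp of $\Sigma$ to a cap through the hyperbolic cylinder
$$dt^2+(e^t+e^{t'})^2d\theta^2,\qquad t+t'=-6T.$$
This is $O(e^{-2T})$-close to the two cusps on $-2T\leq t\leq-T$ and on $-2T\leq t'\leq-T$ respectively. Interpolate between the metrics on all the overlaps. The capped surface is a disc, so we have performed the surgery.

Each piece is coercive, with a constant independent of $T$, by Lemmas \ref{surface} and \ref{cap}. The overlaps are disjoint and have length $T$. For large $T$, Lemma \ref{glue} applies. A conformal change restores $g$ away from the circle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainL}]
Apply Proposition \ref{stable}. Then remove each summand $S^1\times S^{n-1}$ by surgery along $S^1\times\{\mathrm{pt}\}$, using Theorem \ref{surgery}.
\end{proof}

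\section{GJMS operators in high dimensions}\label{high}

From now on $k=0$, $\ell\geq2$ is fixed, $P=P_{2\ell}$, and $n$ is large in terms of $\ell$.

\subsection{Products with a large factor}
We recall the construction of $P$ from \cite{GJMS,FG}. Let $g_\rho$ be the formal family of metrics defining the ambient metric of $g=g_0$, and put $\phi=\log(dv_{g_\rho}/dv_g)$. With primes denoting $\partial_\rho$, we have $\phi'(0)=\mathrm{Scal}/(2(n-1))$ and, to the orders needed here,
\begin{gather}
\rho(g''-g'g^{-1}g'+\phi'g')-(\tfrac n2-1)g'-\phi'g+\Ric(g_\rho)=0,\label{amb1}\\
\phi''=-\tfrac14|g'|^2.\label{amb2}
\end{gather}
Extend a function $u_0$ to $u=\sum_{j<\ell}u_j\rho^j$ so that
\begin{equation}\label{amb3}
2\rho u''-2(\ell-1-\rho\phi')u'+\bigl(\Delta_{g_\rho}+(\tfrac n2-\ell)\phi'\bigr)u=O(\rho^{\ell-1}).
\end{equation}
Then $Pu_0$ is the coefficient of $\rho^{\ell-1}$ on the left, times a positive constant depending only on $\ell$. Perelman's operator is known to appear in such constructions as the dimension tends to infinity, cf.\ \cite{Kh}. We need the following form of this fact.

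\begin{lemma}\label{limit}
Fix $d$. Let $B$ have dimension $d$, and let $F$ be a space form of dimension $n-d$ with scalar curvature in $[0,1]$. Put $Y=\Delta_B+\frac14\mathrm{Scal}_{B\times F}$. Then on $B\times F$
$$P=(Y+\Delta_F)^\ell+\frac1n\sum_{j=0}^\ell T_j\Delta_F^j,$$
where $T_j$ is a natural operator on $B$, of order at most $2\ell-2j$, whose universal coefficients are bounded as $n\to\infty$. If $F$ is flat, $T_j$ scales like $\Delta_B^{\ell-j}$.
\end{lemma}

\begin{proof}
By symmetry $g_\rho=h_\rho+e^{2f_\rho}g_F$, so $\phi=\log(dv_{h_\rho}/dv_{h_0})+(n-d)f$. Suppose that the Taylor coefficients of orders $1,\ldots,j$ of $h$ and $\phi$ are $O(1/n)$. Then those of $f$ are $O(n^{-2})$. The next coefficient of $\phi$ is $O(1/n)$ if $j=0$, and is $O(n^{-2})$ if $j\geq1$, by \eqref{amb2}. The $B$-component of $\Ric(g_\rho)$ is $\Ric(h)-(n-d)(\na^2f+df\otimes df)$, which is bounded to order $j$. So \eqref{amb1} shows that the next coefficient of $h$ is $O(1/n)$. By induction, $\rho\phi'=O(1/n)$ and $\Delta_{g_\rho}+(\frac n2-\ell)\phi'=Y+\Delta_F+O(1/n)$ in all the relevant Taylor coefficients. Now solve \eqref{amb3}.
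\end{proof}

\begin{proposition}\label{surgery23}
For large $n$, the existence of a metric with $P$ positive is preserved by surgery along spheres of dimension $j=2$ or $3$.
\end{proposition}

\begin{proof}
Put $p=n-j-1$. For large $T$, the part $T\leq t\leq2T$ of $dt^2+e^{2t}g_Z$ extends beyond $t=2T$ to a disc $B$ whose curvature is bounded by absolute constants. Indeed, deform $g_Z$ slowly to a round metric, level off the warping function, and close with a large hemisphere. Multiply lengths in $B\times S^p$ by $p$. The sphere then has scalar curvature $1-1/p$, and the curvature of $B$ is $O(p^{-2})$. So $Y\geq1/10$ and $\|u\|^2_{H^i(B)}\leq C\langle u,Y^iu\rangle$ for $i\leq\ell$. On each eigenspace of $\Delta_F$, Lemma \ref{limit} gives
$$E(u)\geq(1-C/n)\langle u,(Y+\Delta_F)^\ell u\rangle\geq c\|u\|^2.$$
Thus for fixed large $n$ the product $B\times S^p$ is coercive, uniformly in $T$, by \eqref{garding}. Glue it to \eqref{end} by Lemma \ref{glue}.
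\end{proof}

\subsection{Acute functions}
We extend $E$ and all norms to functions with values in a real separable Hilbert space by summing over components.

\begin{definition}
Such a function $U$, of class $H^\ell$, is {\em acute} if $\langle U(x),U(y)\rangle\geq0$ for almost all $x,y$.
\end{definition}

Acuteness is preserved by multiplication by non-negative functions and by averaging over a circle action. So it is conformally invariant, and Lemma \ref{glue} holds also for coercivity on acute functions. If $U$ is acute then $|\int\psi U|$ is monotone in $\psi\geq0$. Let $\Omega$ be a compact domain and let $\psi\geq0$ be bounded below by a positive constant on $\Omega$. The Poincar\'e inequality on a fine cover of $\Omega$ then gives, for every $\eta>0$,
\begin{equation}\label{nash}
\|U\|_{L^2(\Omega)}\leq\eta\|\na U\|_{L^2(\Omega)}+C_\eta\Bigl|\int\psi U\Bigr|.
\end{equation}

\begin{proposition}\label{acute}
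Let $(M,g)$ be closed and connected, with $n\geq2\ell+3$. If $E(U)>0$ for every acute $U\neq0$, then $M$ has a metric for which $P$ is positive.
\end{proposition}

\begin{proof}
We first find a continuous symmetric function $N\geq0$ on $M\times M$ with
\begin{equation}\label{Nker}
E(u)-\iint N(x,y)u(x)u(y)\geq c\|u\|^2_{H^\ell}.
\end{equation}
Give $H^\ell(M)$ the Hilbert norm $E(u)+C\|u\|^2$. Then $E$ is represented by $\mathrm{id}-G$ with $G$ compact, and each $N$ is represented by a compact operator. The positive operators $J$ of trace at most $1$ form a weak-$*$ compact convex set. Each has a kernel $\langle U(x),U(y)\rangle$, with $U$ of class $H^\ell$. If $U$ is not acute then $\inf_N\operatorname{tr}((G+N)J)=-\infty$. If $U$ is acute, the infimum is $\operatorname{tr}(GJ)=\operatorname{tr}J-E(U)<1$. The infimum is upper semicontinuous in $J$, so its maximum is less than $1$. By the minimax theorem some $G+N$ has spectrum below $1$, which is \eqref{Nker}.

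We now realise $N$ by handles. Let $C_a$ be the Voronoi cells of a maximal $\delta$-separated set. Write $\bar u_a$ for the mean of $u$ on $C_a$, and put $N_{ab}=\iint_{C_a\times C_b}N=O(\delta^{2n})$. We have $\sum\|u-\bar u_a\|^2_{L^2(C_a)}\leq C\delta^2\|u\|^2_{H^1}$. So for small $\delta$ the double integral in \eqref{Nker} may be replaced by $\sum N_{ab}\bar u_a\bar u_b$.

For each pair $(a,b)$ with $N_{ab}>0$ choose one ball in $C_a$ and one in $C_b$, all disjoint and of radius $\sigma=c\delta^2$. Fix a large $T$ and put $\rho=T\delta^{2n/s}$, so that $\rho/\sigma\to0$ with $\delta$. In normal coordinates on one of these balls,
\begin{equation}\label{trace}
\sum_{j\leq\ell}\rho^{2j-2\ell}\|\partial^jv\|^2_{L^2(B_{3\rho})}\leq C\bigl(\|\partial^\ell v\|^2_{L^2(B_\sigma)}+T^s\|v\|^2_{L^2(B_\sigma)}\bigr).
\end{equation}
To see this, subtract from $v$ its $L^2(B_\sigma)$-projection to the polynomials of degree less than $\ell$, apply the inequalities of Poincar\'e and Hardy to the remainder, and note that $\rho^s\sigma^{-n}=CT^s$.

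Flatten $g$ on each $B_{2\rho}$ by a change supported in $B_{3\rho}$. At the scale $\rho$ this change is $O(\rho^2)$. By \eqref{trace} it alters $E(u)$ by $O(\rho^2T^s)\|u\|^2_{H^\ell}$. Join the two balls $B_\rho$ of the pair $(a,b)$ by a rescaled handle with $2\kappa(\ep\rho)^s=N_{ab}$, so that $\ep=O(1/T)$. If $M$ is orientable, choose the handles to respect the orientation.

Let $u$ be a function on the resulting manifold $M'$, and now let $\bar u_a$ be the means of $\tilde u$. Since $\tilde u-\bar u_a$ is polyharmonic in $B_\rho$, the square of its value at the centre is at most $C\rho^{-n}\|\tilde u-\bar u_a\|^2_{L^2(B_\rho)}$. By \eqref{trace}, summed over all the balls,
$$\delta^{2n}\sum\rho^{-n}\|\tilde u-\bar u_a\|^2_{L^2(B_\rho)}\leq C(T^{-s}+\delta^2)\|\tilde u\|^2_{H^\ell}.$$
Hence Lemma \ref{handle} gives $E_{M'}(u)\geq E(\tilde u)-\sum N_{ab}\bar u_a\bar u_b-\eta\|\tilde u\|_{H^\ell}^2$, where $\eta$ is as small as we please if first $T$ is large and then $\delta$ is small. So $P$ is positive on $M'$. This manifold is a connected sum of $M$ with copies of $S^1\times S^{n-1}$, which we remove by Theorem \ref{surgery}.
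\end{proof}

\section{Positivity of the GJMS operators}\label{cells}

\subsection{Repulsive cells}
For even $\ell$ we shall use an induction, with $n$ fixed, on the number of variables on which the metric depends. A {\em warped structure} on a manifold $B$ of dimension $d\leq n$ is a metric $g_B+\sum f_i^2dy_i^2$ on $B\times T^{n-d}$, where the $f_i$ are positive functions on $B$. Energy and norms are computed in this metric, but only for functions on $B$. Multiplying an $f_i$ by a constant has no effect on our inequalities. For $d=n$ a warped structure is just a metric.

Let $X$ be $\R^d$ or $\R^{d-1}\times S^1_\beta$, where $\beta$ is the length of the circle, with the flat structure $f_i=1$. A {\em cell} for $X$ is a compact manifold with a warped structure which agrees, near its boundary, with the part of $X$ over the Euclidean unit ball.

\begin{definition}
A finite family of cells is {\em repulsive} if there is a $c>0$ with the following property. Whenever cells of the family are inserted in $X$ over finitely many disjoint unit balls, every compactly supported acute $U$ satisfies
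\begin{equation}\label{rep}
E(U)\geq c\Bigl(\|\na^\ell U\|^2+\sum_{\text{\rm cells }C}\|U\|^2_{H^\ell(C)}\Bigr).
\end{equation}
\end{definition}

Lemma \ref{glue} applies equally to the norm in \eqref{rep}, provided the cut-offs vary, and the metric is changed, only inside the cells.

A region filled with small repulsive cells acts as a Dirichlet boundary condition. To state this, consider warped structures $M_\delta$, with $\delta\to0$, and open subsets $\Omega_\delta$ with compact complement. We assume the following, uniformly in $\delta$.
\begin{itemize}
\item[(a)] The curvature is bounded, $\partial\Omega_\delta$ has a smooth two-sided collar of fixed width, and $E$ is coercive on acute functions supported in $\Omega_\delta$.
\item[(b)] Each point outside $\Omega_\delta$ has a neighbourhood of fixed size which, after passing to a double cover if necessary, has a chart in $\delta'X$ with $\delta'$ comparable to $\delta$. In this chart the structure has bounded derivatives and is $O(\delta)$-close to the flat one at the given point.
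\end{itemize}
Here $\delta'X$ is $X$ with lengths multiplied by $\delta'$. If $X$ has a circle factor, the charts are to be equivariant for a circle action that preserves $\Omega_\delta$, and the double covers occur along a submanifold of exceptional orbits. Coercivity may refer to $H^\ell$, or to a norm as in \eqref{rep} with cells containing a fixed neighbourhood of $M_\delta\setminus\Omega_\delta$.

\begin{lemma}\label{fill}
Suppose that $X$ has a repulsive family. For small $\delta$ one can insert rescaled cells outside $\Omega_\delta$ so that $E$ becomes coercive on all acute functions. The types of the cells can be chosen freely from the family.
\end{lemma}

\begin{proof}
Take a maximal $C\delta$-separated set of points, or orbits, among those at distance at least $C\delta$ from $\Omega_\delta$ and from the exceptional orbits. Flatten the structure near each, which is a change $O(\delta)$ at the scale $\delta$, and insert a cell scaled by $\delta'$. Let $r$ be a smoothing of $\delta+\min(1,\operatorname{dist}(\cdot,M_\delta\setminus\Omega_\delta))$. We apply Lemma \ref{glue} to $r^{-2}g$. By (a) and \eqref{hardy}, this metric is uniformly coercive on acute functions supported in $\Omega_\delta$.

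Let $\sigma$ be small and let $U$ be supported in $\{r<\sigma\}$. Every point outside $\Omega_\delta$ is within $O(\delta)$ of a cell. The Poincar\'e inequality there, and Hardy's inequality across the collar, give
$$\|U\|_r^2\leq C\Bigl(\|\na^\ell U\|^2+\sum_{\text{cells }C}\ \sum_{j\leq\ell}\delta^{2j-2\ell}\|\na^jU\|^2_{L^2(C)}\Bigr).$$
On a ball of fixed small radius, or its double cover, the structure is as close as we please, at the scale $r$, to $\delta'X$ with cells inserted. So \eqref{rep}, rescaled, gives $E(U)\geq c\|U\|_r^2$ if $U$ is acute and is also supported in such a ball.

Separate the two regions by cut-offs which are functions of $\log r/\log\sigma$, varying on $\sigma^2<r<\sigma$. Subdivide $\{r<\sigma\}$ by cut-offs subordinate to the small balls and constant on each cell. In the metric $r^{-2}g$ all their derivatives are small when $\sigma$ is small and $\delta\ll\sigma^2$.
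\end{proof}

\subsection{Collapsing a circle}
Put $m=2$ if $\ell$ is even and $m=4$ if $\ell$ is odd. In both cases $m<2\ell$; this is where $\ell=1$ is excluded. Let the circle act on $S^1$ by rotation and on $S^3\subset\mathbb C^2$ by $(e^{i\theta}z_1,e^{2i\theta}z_2)$. For $0<\tau\leq1$ multiply the lengths of the orbits in the round $S^{m-1}$ by $\tau$, leaving the orthogonal directions unchanged. These metrics have uniformly bounded curvature, and by O'Neill's formula their scalar curvature is at least that of the round metric. After rescaling by factors bounded above and below, we obtain metrics $\gamma_\tau$ for which the lowest eigenvalue of $\Delta+\frac14\mathrm{Scal}$ is $\frac14(m-1)(m-2)$, as it is for the round $\gamma_1$.

The lowest eigenfunction $\psi_\tau$ is circle invariant. Both $\psi_\tau$ and the scale factor depend smoothly on $\tau^2\in[0,1]$, so $\psi_\tau$ may be taken uniformly bounded above and below.

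\begin{lemma}\label{cone}
For large $n$, the products of the cones $dr^2+r^2\gamma_\tau$ with $\R^{n-m}$ satisfy $E(U)\geq c\|U\|_r^2$ for acute $U$ compactly supported in $r>0$, with $c$ independent of $\tau$. The same holds if some of the flat directions are treated as the $y_i$ of a warped structure.
\end{lemma}

\begin{proof}
On the cone, $Y=\Delta+\frac14\mathrm{Scal}$ is non-negative and respects the eigenspaces on the link. On multiples of $\psi_\tau$ it acts as the radial Laplacian of $\R^m$. Let $U_0$ be the component of $U$ along $\psi_\tau$. Under the Mellin transform of $r^{m/2-\ell}U_0$, with dual variable $\nu$, the form $\langle U_0,Y^\ell U_0\rangle$ has the multiplier
$$\prod_{j=0}^{\ell-1}\bigl(\nu^2+(\tfrac m2+\ell-2-2j)^2\bigr)\geq1.$$
The inequality holds because the integers in the brackets are odd. Thus $\|r^{-\ell}U_0\|^2\leq\langle U,Y^\ell U\rangle$. Inequality \eqref{nash} holds uniformly on the links with $\psi=\psi_\tau$, since their normalised measure is the round one and $\gamma_\tau\leq C\gamma_1$. Hence
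$$\|r^{-\ell}U\|\leq\eta\|r^{1-\ell}\na U\|+C_\eta\|r^{-\ell}U_0\|.$$
Combined with the G\aa rding inequality $\langle U,Y^\ell U\rangle\geq c\|U\|_r^2-C\|r^{-\ell}U\|^2$, this gives $\langle U,Y^\ell U\rangle\geq c\|U\|_r^2$ for acute $U$ on the cone. Here $c$ is independent of $\tau$ and $n$.

Apply this on each slice of the product with $F=\R^{n-m}$, and use $(Y+\Delta_F)^\ell\geq Y^\ell+\Delta_F^\ell$. By interpolation, $\langle U,(Y+\Delta_F)^\ell U\rangle$ controls all the norms $\|r^{i+j-\ell}\na_{\rm cone}^i\Delta_F^{j/2}U\|^2$ with $i+j\leq\ell$, uniformly in $n$. These bound the terms $\langle U,T_j\Delta_F^jU\rangle$ of Lemma \ref{limit}, so the error there is absorbed for large $n$.
\end{proof}

\begin{proposition}\label{collapse}
Let $2\ell<d\leq n$. If $\R^{d-1}\times S^1_\beta$ has a repulsive family, then $\R^d$ has a repulsive cell. As a manifold it is obtained from the ball in two steps. First, tubular neighbourhoods of finitely many small round spheres $S^{d-m}$ are replaced by $D^{d-m+1}\times S^{m-1}$. Then cells of the family, of freely chosen types, are inserted along principal orbits in each of these pieces.
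\end{proposition}

\begin{proof}
Choose small round spheres of codimension $m$, lying in disjoint balls inside the unit ball $B$, so that no non-zero polynomial of degree less than $\ell$ vanishes on their union $Z$. As $m<2\ell$, functions in $H^\ell$ have traces on $Z$. By compactness, $\|U\|_{H^\ell(B)}\leq C\|\na^\ell U\|_{L^2(B)}$ for $U$ vanishing near $Z$.

Let $r=e^{-t}$ be the distance to $Z$ near $Z$, and let $r=1$ near $\partial B$. Near $Z$ the metric $r^{-2}g$ is $O(e^{-t})$-close to
\begin{equation}\label{slow}
dt^2+\gamma_{\tau(t)}+e^{2t}(g_Z+|dy|^2)
\end{equation}
with $\tau\equiv1$. More generally, let $\log\tau(t)$ have sufficiently small derivatives. Localise to long intervals in $t$ and small balls in $Z$. Lemmas \ref{glue} and \ref{cone} show that \eqref{slow} is uniformly coercive on acute functions supported in $t>t_0$, for some $t_0$.

In the flat metric this gives, for a fixed cut-off $\zeta$ near $Z$ and acute $U$ vanishing near $Z$,
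$$\|\zeta U\|_r^2\leq CE(\zeta U)\leq C\|U\|^2_{H^\ell(B)}\leq C\|\na^\ell U\|^2_{L^2(B)}.$$
Since $E(U)=\|\na^\ell U\|^2$ on flat space, \eqref{rep} holds for the non-compact cell $(B\setminus Z,r^{-2}g)$. Far out along its ends, change the metric to \eqref{slow}, with $\tau$ decreasing slowly from $1$ to $\delta$ and equal to $\delta$ for $t\geq t_1$. By Lemma \ref{glue}, \eqref{rep} persists with a constant independent of $\delta$.

Beyond $t=t_1+2$ level off the factor $e^{2t}$, and close each component of $\R\times Z$ with a large hemisphere. This has uniformly bounded geometry. With $\Omega_\delta=\{t<t_1+1\}$, conditions (a) and (b) hold for $X=\R^{d-1}\times S^1_\beta$. The constants do not depend on the number or position of the copies of $B$. Now apply Lemma \ref{fill}, filling all the copies in the same way.
\end{proof}

\subsection{Even $\ell$}

\begin{proposition}\label{even}
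If $\ell$ is even and $n$ is large, then for $2\ell+2\leq d\leq n$ the space $\R^d$ has a repulsive cell diffeomorphic to the ball relative to its boundary.
\end{proposition}

\begin{proof}
First let $d=2\ell+2$. On $H^2\times\R^{d-2}$ we have $Y=\Delta-\frac12$, while the spectrum of $\Delta$ starts at $\frac14$. Let $\psi_1\geq0$ be the first Dirichlet eigenfunction of the product of a large disc and a large ball, extended by zero. Then $-Y\psi_1$ is a non-zero positive measure. Convolve $\ell/2$ copies of $\psi_1$ with a smooth non-negative bump function invariant under the isotropy group. Since $Y$ commutes with convolution, we get $\psi\in C_c^\infty$ with $(-Y)^{\ell/2}\psi\geq0$, the inequality being strict on some closed ball $\Omega$.

Choose a metric on the unit ball $B\subset\R^d$ which is Euclidean near $\partial B$ and contains an isometric copy of a neighbourhood of $\operatorname{supp}\psi$. Take $f_i=1$. For acute $U$, \eqref{nash} gives
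$$\|U\|_{L^2(\Omega)}\leq\eta\|\na U\|_{L^2(B)}+C_\eta\|Y^{\ell/2}U\|_{L^2(B)}.$$
A solution of $Y^{\ell/2}u=0$ in $B$ that vanishes on $\Omega$ is zero, by repeated use of unique continuation for $Y$. Compactness therefore gives, for scalar and hence for vector valued functions,
$$\|U\|_{H^{\ell-1}(B)}\leq\eta\|\na^\ell U\|_{L^2(B)}+C_\eta\bigl(\|Y^{\ell/2}U\|_{L^2(B)}+\|U\|_{L^2(\Omega)}\bigr).$$
For acute $U$ the last term may be dropped, by the previous inequality. On $\R^d$ with copies of $B$ inserted, integration by parts gives $\|\na^\ell U\|^2\leq C(\|Y^{\ell/2}U\|^2+\sum\|U\|^2_{H^{\ell-1}(B)})$. Together these prove \eqref{rep} with $\|Y^{\ell/2}U\|^2$ in place of $E(U)$, and with a constant independent of $n$. By Lemma \ref{limit} the two differ by $O(1/n)\sum\|U\|^2_{H^\ell(B)}$. So the cell is repulsive for large $n$. We now fix $n$.

Suppose that $C$ is a cell of the required kind for $\R^{d-1}$, with $d\geq2\ell+3$. Regard $y_1$ as a coordinate of period $\beta$. Then $C\times S^1_\beta$ is a cell for $\R^{d-1}\times S^1_\beta$. The energy of $U$ is the sum of the energies of its circle average, which is acute, and of the remainder $U'$. Since $\|U'\|\leq C\beta\|\na U'\|$, it follows from \eqref{garding} that this cell is repulsive, uniformly for small $\beta$.

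Form a second cell by replacing a neighbourhood of one circle in the flat part of the first by a $d$-dimensional Schwarzschild metric, scaled to have period $\beta$. Its product with $T^{n-d}$ is Ricci flat, so it has energy $\|D^\ell U\|^2$, and Lemma \ref{kernel} applies in dimension $d$. As $\beta\to0$ the overlap becomes arbitrarily long in the variable $\log r$. Since $d-1>2\ell$, \eqref{hardy} and Lemma \ref{glue} show that the two cells form a repulsive family for small $\beta$.

Apply Proposition \ref{collapse}, using the second cell exactly once in each $D^{d-1}\times S^1$. This turns $D^{d-1}\times S^1$ back into $S^{d-2}\times D^2$. The new cell is therefore a ball.
\end{proof}

\subsection{Odd $\ell$}
The negative mode of the Schwarzschild metric was found in dimension four by Gross, Perry and Yaffe \cite{GPY}. It is known in all dimensions, see \cite{De} and the references there, but we include a short verification. The second variation below is a relative of the one computed by Matsumoto \cite{Ma}.

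\begin{lemma}\label{unstable}
Let $\ell\geq3$ be odd. For small $\ep>0$ there is a metric on $\R^2\times S^{n-2}$, equal to a flat product $S^1\times\R^{n-1}$ outside a compact set, with
$$E(v)\geq c\|v\|_r^2\ \text{ on }\mathcal H,\qquad\int P1\geq c\ep^2,\qquad\|r^\ell P1\|\leq C\ep^2.$$
The positive constants $c,C$ are independent of $\ep$.
\end{lemma}

\begin{proof}
Put $a=n-2$ and $h_0=a(Vd\theta^2+V^{-1}dr^2)-2r^2g_S$. For $g_\infty$ one has $|\na h_0|^2=(a+2)Vr^{-2}|h_0|^2$ and $2\mathring Rh_0=(a-1)(a+2)r^{-a-1}h_0$, and $|h_0|$ is constant. So the quadratic form of the Lichnerowicz Laplacian $\Delta_L=\na^*\na-2\mathring R$ on $r^{-a}h_0$ is a positive multiple of
$$\int_1^\infty\bigl((a^2+a+2)Vr^{-a-2}-(a-1)(a+2)r^{-2a-1}\bigr)dr=-\frac{a-1}{a+1}.$$
The essential spectrum of $\Delta_L$ is non-negative. Hence $\Delta_Lh=\mu h$ for some $\mu<0$ and some exponentially decaying $h\neq0$. The trace and divergence of $h$ satisfy the same equation for the non-negative operator $\Delta$, so they vanish.

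Consider $g=g_\infty+\ep h$. Its Ricci tensor is $\frac12\ep\mu h+O(\ep^2)$. By \eqref{amb1}, $g_\rho=g_\infty+\ep f(\rho)h+O(\ep^2)$, where $f=\sum f_j\rho^j$ satisfies $f_0=1$ and $j(n-2j)f_j=\mu f_{j-1}$. Thus $(-1)^jf_j>0$ for $j<n/2$. Since $\ell$ is odd, the coefficient of $\rho^{\ell-2}$ in $(f')^2$ is negative. By \eqref{amb2}, $\phi'=O(\ep^2)$ and the coefficient of $\rho^{\ell-1}$ in $\phi'$ is $c\ep^2|h|^2+O(\ep^3)$, with $c>0$. In \eqref{amb3} with $u_0=1$ we then have $u=1+O(\ep^2)$, and so
$$P1=c_1\Delta u_{\ell-1}+c_2\ep^2|h|^2+O(\ep^3),\qquad c_2>0.$$
All the terms decay exponentially. With Lemma \ref{kernel} this gives the three inequalities for $g$. They persist if we cut $g$ off to the flat metric on $R<r<2R$, with $R$ large in terms of $\ep$, because $P1=O(R^{3-n-2\ell})$ there.
\end{proof}

\begin{proposition}\label{odd}
Let $\ell\geq3$ be odd. For some $\beta$ the space $\R^{n-1}\times S^1_\beta$ has a repulsive cell, obtained by surgery along finitely many of the circles with the product framing.
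\end{proposition}

\begin{proof}
Choose finitely many points $x_i$ in the unit ball so that $|q|^2=\sum q(x_i)^2$ is a norm on polynomials $q$ of degree less than $\ell$. At each $x_i$ insert the metric of Lemma \ref{unstable} with lengths multiplied by a small $\lambda$; this determines $\beta$. Let $E_C$ be the integral of the energy density over this cell $C$. On the flat part the density is $|\na^\ell u|^2$, so it suffices to show that $E_C$ is coercive on $H^\ell(C)$. Let $r$ be comparable to $\lambda$ plus the distance to the caps.

For a polynomial $q$ let $\tilde q$ equal $q(x_i)$ on the $i$th cap and equal $q$ beyond distance $O(\lambda)$ from the caps, interpolating at the scale $\lambda$. Fix a ball $B_0$ away from the $x_i$. Every $u$ is uniquely $\tilde q+v$, with $v$ orthogonal to the polynomials of degree less than $\ell$ over $B_0$. For functions with this orthogonality on the unmodified flat cell, the Poincar\'e inequality and \eqref{hardy} give $\|v\|_r\leq C\|\na^\ell v\|$. Localising between the flat cell and the caps, as in Lemma \ref{glue}, we get $E_C(v)\geq c\|v\|_r^2$ for small $\lambda$, with $c$ independent of $\ep$.

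The density of $E_C(\tilde q,\cdot)$ is supported within $O(\lambda)$ of the caps. After rescaling, $\tilde q=q(x_i)+O(\lambda)|q|$ there, with all derivatives. Lemma \ref{unstable} gives, as $\lambda\to0$,
$$E_C(\tilde q)\geq(c\ep^2-o(1))\lambda^s|q|^2,\qquad|E_C(\tilde q,v)|\leq(C\ep^2+o(1))\lambda^{s/2}|q|\,\|v\|_r.$$
So $E_C$ is coercive if first $\ep$ and then $\lambda$ is small.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{mainP}]
We may assume that $M$ is connected. For large $n$ the space $\R^n$ has a repulsive cell, by Proposition \ref{even} if $\ell$ is even and by Propositions \ref{collapse} and \ref{odd} if $\ell$ is odd. Apply Lemma \ref{fill} to any metric on $M$, with $\Omega_\delta$ empty, and then apply Proposition \ref{acute}. This gives a metric with $P$ positive on a manifold $M'$ obtained from $M$ by inserting finitely many copies of the cell. If $\ell$ is even, $M'$ is diffeomorphic to $M$ and we are done.

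Let $\ell$ be odd. Each surgery in the first step of Proposition \ref{collapse} adds a summand $S^3\times S^{n-3}$ to the ball, which remains simply connected and spin. The second step consists of surgeries along principal orbits with the invariant framing. Each of these adds a summand that is an $S^{n-2}$-bundle over $S^2$, determined by the framing. We may move the orbit to the boundary $S^{n-4}\times S^3$, where the action is locally the linear action on $\R^{n-4}\times\mathbb C^2$ with weights $(1,2)$. As $1+2$ is odd, this action defines the same element of $\pi_1SO(n)$ as a rotation of a single plane. The framing is therefore that of the standard round circle in $\R^n$, and the summand is $S^2\times S^{n-2}$.

Thus $M'$ is a connected sum of $M$ with copies of $S^2\times S^{n-2}$ and $S^3\times S^{n-3}$. Proposition \ref{surgery23} removes them. All the lower bounds imposed on $n$ have depended only on $\ell$.
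\end{proof}

\end{document}
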